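\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title[K-stable polarizations of del Pezzo surfaces]{K-stable polarizations of cubic, quartic and quintic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Fut}{\operatorname{Fut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\NA}{\operatorname{NA}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\bK}{\mathbf{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
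\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine which K\"ahler classes on a smooth del Pezzo surface of degree $3$, $4$ or $5$ contain a constant scalar curvature K\"ahler metric. The answer is a valuative criterion which involves only the lines on the surface. It consists of $10$ inequalities in degree $5$, of $56$ inequalities in degree $4$, and of $135$ one-parameter families of inequalities in degree $3$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro_section}

All varieties are defined over $\C$. A \emph{line} on a del Pezzo surface $X$ is a $(-1)$-curve. A \emph{valuation} is one of the form $v=t\cdot\ord_E$, where $t\in\Q_{\geq0}$ and $E$ is a prime divisor over $X$. We write $A(v)$ for its log discrepancy. For an ample class $L\in\operatorname{N}^1(X)_\R$, we put
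\[
S_L(v):=\frac{t}{(L^2)}\int_0^\infty\vol(L-xE)\,dx,\qquad
\beta_L(v):=A(v)+\frac{d}{d\tau}\Big|_{\tau=0}S_{L+\tau K_X}(v).
\]
The invariant $\beta_L$ is that of Dervan and Legendre \cite{DL}, in the form given in \cite{BJ}. Let $\sV(X)$ be the set of nontrivial monomial valuations with rational weights $(p,q)\geq(0,0)$ along two lines at their intersection point.

Our main result is the following.

\begin{thm}\label{mainthm}
Let $X$ be a smooth del Pezzo surface of degree $3$, $4$ or $5$, and let $L$ be any K\"ahler class on $X$. The following are equivalent.
\begin{enumerate}
\item $L$ contains a constant scalar curvature K\"ahler $($cscK$)$ metric.
\item $(X,L)$ is uniformly K-stable.
\item There is $\delta>0$ with $\beta_L(v)\geq\delta S_L(v)$ for every valuation $v$.
\item There is $\delta>0$ with $\beta_L(v)\geq\delta A(v)$ for every $v\in\sV(X)$.
\end{enumerate}
\end{thm}

In degrees $4$ and $5$ the criterion is finite.

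\begin{thm}\label{finite_thm}
In degree $5$, the above conditions hold if and only if $\beta_L(\ord_C)>0$ for the $10$ lines $C$. In degree $4$, they hold if and only if $\beta_L(\ord_C)>0$ for the $16$ lines $C$ and $\beta_L(\ord_y)>0$ for the $40$ points $y$ where two lines meet.
\end{thm}

The ten inequalities are written out in Remark \ref{quintic_rmk}. The $40$ points cannot be omitted (Example \ref{quartic_ex}).

By Tian's theorem \cite{tian}, the class $-K_X$ contains a cscK metric. So do the nearby classes, by LeBrun and Simanca \cite{LS}. Fujita \cite{fjt_open} proved the algebraic counterpart, with an explicit neighborhood, for all uniformly K-stable log Fano pairs. Openness around an arbitrary polarization of a smooth variety now follows from the work of Boucksom and Jonsson \cite{BJ} and Trusiani's proof of the uniform Yau--Tian--Donaldson conjecture \cite{tru1, tru2}. These results do not say where the open set of stable classes ends.

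For toric del Pezzo surfaces the cscK classes are known (see \cite{CM2}). In the non-toric case, sufficient conditions come from $\alpha$-invariants \cite{dervan, CM1} and from gluing \cite{AP}. Obstructions were found by Ross and Thomas \cite{RT} and by Cheltsov and Martinez-Garcia \cite{CM2}. The latter authors posed the problem of describing all stable classes, and regarded it as probably out of reach. Recently Zhang and Zhou \cite{ZZ} showed that special test configurations suffice for classes with $3(K_X^2)(L^2)>2(K_X\cdot L)^2$. Theorem \ref{mainthm} solves the problem on the whole K\"ahler cone of every surface of degree $3$, $4$ or $5$. It also extends the valuative criterion of Fujita and Li \cite{fjt_val, li} to all polarizations of these surfaces. We do not settle degrees $1$ and $2$.

The proof has three steps. First, we bound the Donaldson--Futaki invariant of an arbitrary test configuration from below by a Ding-type invariant of a single valuation, computed for a \emph{different} polarization (Propositions \ref{fiber_prop} and \ref{collar_prop}). For $L=-K_X$ this is essentially Berman's inequality \cite{berman}. Second, we estimate the new invariant by flags, in the manner of Abban and Zhuang \cite{AZ}. This succeeds unless the valuation is centered on one of a few \emph{critical} lines. Third, along a critical line we pass to a toric degeneration and prove an inequality for convex functions on its polygon (Proposition \ref{convex_prop}). Here we borrow Donaldson's reduction to functions with one crease \cite{don} and the use of cones over the boundary from Zhou and Zhu \cite{ZZh}.

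Section \ref{pre_section} fixes the notation. Section \ref{weight_section} expresses the Donaldson--Futaki invariant through Okounkov polygons. The three steps occupy Sections \ref{reduction_section}, \ref{flag_section} and \ref{critical_section}. The theorems are proved in Section \ref{proof_section}.

\section{Preliminaries}\label{pre_section}

From now on $X$ is a smooth del Pezzo surface of degree $d\in\{3,4,5\}$, $K:=K_X$, and $L$ is a K\"ahler class, that is, an ample $\R$-divisor class. We write $x_+:=\max\{x,0\}$.

\subsection{Uniform K-stability}

\begin{definition}[{\cite{BHJ, dervan, tru2}}]
A \emph{test configuration} consists of a smooth projective threefold $\sX$ with a $\G_m$-equivariant morphism to $X\times\pr^1$ which is an isomorphism away from $0\in\pr^1$, and a class $\sL$, ample over $\pr^1$, which is the pullback of $L$ plus an $\R$-divisor supported on $\sX_0$. Put $a_0:=-2(K\cdot L)/(L^2)$ and
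\[
\DF:=\frac{(\sL^2\cdot K_{\sX/\pr^1})+\frac{a_0}{3}(\sL^3)}{(L^2)},\qquad
J^{\NA}:=\frac{(\sL\cdot L^2)-\frac13(\sL^3)}{(L^2)}.
\]
We call $(X,L)$ \emph{uniformly K-stable} if $\DF\geq\delta J^{\NA}$ for some $\delta>0$ and all test configurations.
\end{definition}

Since $X$ has no holomorphic vector fields, the following applies.

\begin{thm}[{\cite{tru1, tru2}, with \cite{BJ, MW}}]\label{ytd_thm}
The class $L$ contains a cscK metric if and only if $(X,L)$ is uniformly K-stable. In that case $(X,L)$ is uniformly K-stable for models; in particular, there is $\delta>0$ with $\beta_L(v)\geq\delta S_L(v)$ for all valuations $v$.
\end{thm}

\subsection{Valuations on a smooth surface}

A \emph{flag} $(C,y)$ is a smooth curve with a point on it. For an effective divisor $\Gamma$, we put $\lambda:=\ord_C\Gamma$ and $u:=((\Gamma-\lambda C)\cdot C)_y$.

\begin{lemma}\label{local_lem}
Let $v$ be a valuation whose closed center contains $y$.
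\begin{enumerate}
\item We have $v(\Gamma)\leq v(C)\lambda+(A(v)-v(C))u$.
\item Assume that the center is $y$. Let $z_1,z_2$ be local coordinates, let $w$ be the monomial valuation with $w(z_i)=v(z_i)$, and put $\delta:=A(v)-A(w)\geq0$. Then $v(\Gamma)\leq w(\Gamma)+\delta k$, where $k$ is the lattice length of the Newton segment of the $w$-initial form of $\Gamma$.
\item In {\rm(2)}, assume that $v$ is \emph{tangent} to $C=\{z_2=0\}$, that is, $v(z_2)>v(z_1)$ or $v$ is a multiple of $\ord_y$. Then $v(\Gamma)\leq\xi_1\lambda+\xi_2(\lambda+u)$ with constants $\xi_1,\xi_2\geq0$ such that $\xi_1+2\xi_2=A(v)$ and $\xi_1\leq v(C)\leq\xi_1+\xi_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $u>0$. By inversion of adjunction, $C+(\Gamma-\lambda C)/u$ is log canonical near $y$.

(2) Take a toric resolution containing the divisor of $w$. The center of $v$ meets the open orbit of this divisor. Apply (1) there.

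(3) The monomial $z_1^uz_2^\lambda$ occurs in the equation of $\Gamma$. If $v(z_2)>v(z_1)$, then $k\leq u/2$; otherwise $\delta=0$. Take $\xi_1=v(z_2)-v(z_1)$ and $\xi_2=v(z_1)+\delta/2$.
\end{proof}

\subsection{A normal form for the polarization}\label{normal_section}

As in \cite{CM2}, we scale $L$ so that $K+L$ is pseudo-effective but not big. Its negative part consists of disjoint lines, and its positive part is a multiple of a conic class $F$. Thus there is a contraction $\pi\colon X\to X'$ of disjoint lines $E_i$ to points $p_i$ such that
\[
L=-K+B+bF,\qquad B=\sum_i(1-\varepsilon_i)E_i,\qquad 1\geq\varepsilon_1\geq\varepsilon_2\geq\dots>0,\quad b\geq0,
\]
and one of the following holds.
\begin{itemize}
\item \emph{Type P}: $X'=\pr^2$. If $b>0$, then $\varepsilon_1=1$ and $|F|$ is the pencil of lines through $p_1$.
\item \emph{Type Q}: $X'=\pr^1\times\pr^1$, and $|F|$ is one of the rulings.
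\end{itemize}
In type P, the other lines of $X$ are the curves $L_{ij}$ joining $p_i$ and $p_j$ and the conics through five points. In type Q, they are the rulings through the $p_i$, the $(1,1)$-curves through three points, and the $(1,2)$- and $(2,1)$-curves through five points. Distinct lines have intersection number at most one.

We have $1<a_0\leq2$, and $a_0=2$ only if $L=-K$. We shall use a parameter $a\in[a_0,2]$. Put
\[
\alpha:=3-a\in[1,2],\qquad \gamma(r):=r^2-r^3/3,\qquad \theta_i:=\varepsilon_i(1-\varepsilon_i)/\alpha,
\]
\begin{equation}\label{gamma_eq}
\gamma_i:=\gamma(\varepsilon_i)+(2-\varepsilon_i)\theta_i=\frac{2\varepsilon_i-a\gamma(\varepsilon_i)}{\alpha}.
\end{equation}
This is a strictly increasing function of $\varepsilon_i$, with value $2/3$ at $\varepsilon_i=1$. So there is a unique $r_i\in[\varepsilon_i,1]$ with $\gamma(r_i)=\gamma_i$. Since $\alpha\leq2$,
\begin{equation}\label{lower_eq}
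\gamma_i\geq\varepsilon_i-\varepsilon_i^2/2+\varepsilon_i^3/6\geq2\varepsilon_i/3.
\end{equation}

Assume $b>0$. The singular fibers of $|F|$ are $F_z=E_z+E'_z$, where $z$ runs over a set $I$ of $8-d$ indices. For a smooth fiber $F_z$ we put $\varepsilon_z:=0$. Set
\[
\kappa_z:=\varepsilon_z-a\varepsilon_z^2/2,\qquad D_z:=2-(a-1)(b+2)-\kappa_z.
\]
The definition of $a_0$ can be rewritten as
\begin{equation}\label{kappa_eq}
2-(a-1)(b+2)=\frac12\sum_{i\in I}\kappa_i\qquad\text{for }a=a_0.
\end{equation}

\begin{definition}\label{J_dfn}
Put $\tilde B:=\sum(1-r_i)E_i$ and $\tilde L:=-K+\tilde B$. For a valuation $v$, set
\[
J(v):=\frac{(\tilde L^2)}{2}\left(A(v)+v(\tilde B)-S_{\tilde L}(v)\right).
\]
Set $D(v):=bD_z\,v(F_z)$ if $b>0$ and the center of $v$ lies in $F_z$, and $D(v):=0$ otherwise.
\end{definition}

\section{Total weights and Okounkov polygons}\label{weight_section}

\subsection{The total weight}

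Fix the total space $\sX$ of a test configuration, and write $\sX_0=\sum_vm_v\sX_v$. The components are indexed by the finite set $\Sigma$ of valuations $v=m_v^{-1}\ord_{\sX_v}|_{\C(X)}$, which contains the trivial valuation \cite{BHJ}. We identify a pair $\zeta=(M,\varphi)\in\operatorname{N}^1(X)_\R\times\R^\Sigma$ with the class $M+\sum m_v\varphi(v)\sX_v$ on $\sX$. For a curve $C\subset X$, the strict transform of $C\times\pr^1$ has class $[C]:=(C,\,v\mapsto-v(C))$. Put $\bK:=(K,A)$.

Take local coordinates $z_1,z_2$ at a point of $X$ or $X'$, and order the monomials by a rational weight and a tie-break. Let $\nu(\Gamma)\in\R^2$ be the exponent of the initial monomial of a divisor $\Gamma$, or of $\pi_*\Gamma$ if we work on $X'$. Up to an integral affine transformation, this is the valuation $(\lambda,u)$ of a flag on a blowup of $X$. For ample $M$, let $\Delta(M)$ be the corresponding Okounkov body. It is a polygon of area $(M^2)/2$ by \cite{LM, KLM}.

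The \emph{concave transform} $G$ of $\zeta$ is the concave function on $\Delta(M)$ whose superlevel set $\{G\geq t\}$, for $t<\max G$, is the closure of
\[
\{\nu(\Gamma)\mid 0\leq\Gamma\sim_\Q M,\ \ v(\Gamma)+\varphi(v)\geq t\text{ for all }v\in\Sigma\}
\]
(see \cite{BC, WN}). It is jointly concave in $\zeta$ and the point, and it is defined for real $M$ by continuity. We put $W(\zeta):=\int_{\Delta(M)}G$.

Adding a constant $c$ to $\varphi$ adds $c(M^2)/2$ to $W$. If $\varphi>0$, decomposing sections into weight spaces gives $W(\zeta)=\vol_\sX(\zeta)/6$ (cf.\ \cite{li2}). So $W$ is independent of $\nu$, homogeneous of degree three, and of class $C^1$ by \cite{BFJ}. Let $W_\eta(\zeta)$ be its derivative in the direction $\eta$. For a flag $(C,y)$ on $X$,
\begin{equation}\label{trace_eq}
W(\zeta-\theta[C])=\int_{\lambda\geq\theta}G,\qquad W_{[C]}(\zeta)=\int_0^{(M\cdot C)}G(0,u)\,du.
\end{equation}

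Set $Z_a:=W_\bK+aW$. The divisor $K_{\sX/\pr^1}-\bK=\sum(m_v-1)\sX_v$ is effective. Hence, for a test configuration $\sL=\zeta$,
\begin{equation}\label{DF_eq}
\frac{(L^2)}{2}\DF\geq Z_{a_0}(\zeta),\qquad \frac{(L^2)}{2}J^{\NA}=\frac{(L^2)}{2}\max G-W(\zeta).
\end{equation}

\begin{lemma}\label{mono_lem}
Let $\eta=(H,\psi)$ and $\eta'=(H',\psi')$ be the classes of effective $\R$-divisors on $\sX$ without common components, with $(H\cdot H')=0$. Then $W_\eta(\zeta-x\eta')$ is nonincreasing in $x$.
\end{lemma}

\begin{proof}
For integral effective divisors $\sD,\sD'$ without common components, we have $H^0(\sM+\sD-\sD')\cap H^0(\sM)=H^0(\sM-\sD')$ inside $H^0(\sM+\sD)$. Thus
\[
\vol(\sM+\sD)-\vol(\sM)\geq\vol(\sM+\sD-\sD')-\vol(\sM-\sD').
\]
This extends to $\R$-divisors. It passes to $W$ because $(H\cdot H')=0$.
\end{proof}

\subsection{Adding the canonical class}

Put $o:=(1,1)$ and $\Delta:=\Delta(M)$. For small $\tau>0$, put $\Delta_\tau:=\Delta(M+\tau K)+\tau o$. Let $G_\tau$ be the concave transform of $\zeta+\tau\bK$, translated to $\Delta_\tau$.

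\begin{lemma}\label{logform_lem}
We have $G_\tau\geq G$ on the interior of $\Delta\cap\Delta_\tau$.
\end{lemma}

\begin{proof}
Let $M$ be an ample line bundle and $s\in H^0(M)$, with $\nu(s)$ in the interior of $\Delta(M)$. We claim that some $s'\in H^0(M+K)$ satisfies $\nu(s')=\nu(s)-o$ and $v(s')\geq v(s)-A(v)$ for all $v$.

Let $(C,y)$ be the flag of $\nu$, on a blowup of $X$. Remove $\lambda C$ and the negative part of $M-\lambda C$ from the pullback of $\operatorname{div}(s)$. The rest is effective, nef and big, so its support is connected. Since $\nu(s)$ is interior, this support meets $C$ at $y$ and at another point. Hence, on a log resolution $Y$, the total transform of $\operatorname{div}(s)$ contains a cycle of curves through $C$ with a node at $y$. As $H^1(Y,K_Y)=0$, there is a $2$-form $\vartheta$ with logarithmic poles on this cycle whose residue on $C$ has a pole at $y$. Then $s':=s\otimes\vartheta$ proves the claim.

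To prove the lemma, we may take $\zeta$, $\tau$ and the interior point $x$ to be rational. By convexity, $x$ is interior to $\Delta_{\tau'}$ for all $\tau'\in[0,\tau]$. If $t<G(x)$ and $m$ is divisible, there is $s\in H^0(mM)$ with $\nu(s)=mx$ and $v(s)+m\varphi(v)\geq mt$ on $\Sigma$. Applying the claim $m\tau$ times gives $G_\tau(x)\geq t$.
\end{proof}

For a function $\ell$ on $\R^2$, we put
\[
\Fut(\ell):=\frac{d}{d\tau}\Big|_{\tau=0}\int_{\Delta_\tau}\ell+a\int_\Delta\ell.
\]
Suppose that $\nu$ refines a monomial valuation $w$, and let $\ell_w(x):=\langle w,x-o\rangle$. Then
\begin{equation}\label{beta_eq}
\Fut(\ell_w)=\frac{(L^2)}{2}\beta_L(w)\qquad\text{for }M=L,\ a=a_0.
\end{equation}
For a toric polygon, all edges of $\Delta_\tau$ move inwards with unit speed. Then $\Fut(\ell)=a\int_\Delta\ell-\int_{\partial\Delta}\ell$, with the lattice length on $\partial\Delta$.

\begin{lemma}\label{toric_lem}
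Let $\ell$ be affine with $\ell(o)=0$. Start with the toric polygon of $-K_{X'}$, a triangle or a square with center $o$, for which $\Fut(\ell)=0$.
\begin{enumerate}
\item Cutting off a corner of size $\varepsilon_i$ at a vertex $P$ adds $\alpha\gamma_i\ell(P)/2$ to $\Fut(\ell)$.
\item Moving the edges of a fiber $F_z$ outwards by $b$ adds $bND_z$, where $-N$ is the slope of $\ell$ in this direction.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The segment cutting the corner at size $h$ has length $h$, and $\ell$ has mean $(2-h)\ell(P)/2$ on it. Integration gives $(2\varepsilon_i-a\gamma(\varepsilon_i))\ell(P)/2$.

(2) For a smooth fiber we add a rectangle, and the change is
\[
2bN-(2a-2)N\int_1^{b+1}\rho\,d\rho=bN(2-(a-1)(b+2)).
\]
For a singular fiber, $\ell$ also drops by $bN$ on the cut corner. This contributes $-bN\kappa_z$.
\end{proof}

\subsection{The polygon of a flag}\label{polygon_section}

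Let $(C,y)$ be a flag on $X$. As long as $M-\lambda C$ is big, its negative part is $\sum_\Gamma(\lambda(C\cdot\Gamma)-(M\cdot\Gamma))_+\Gamma$, where $\Gamma$ runs over the lines. We call the lines which occur \emph{contracted}. They are pairwise disjoint. By \cite{LM}, the polygon is
\[
n(\lambda)\leq u\leq((M-\lambda C)\cdot C)-n'(\lambda),
\]
where $n$ and $n'$ are the intersection numbers of the negative part with $C$ at $y$ and away from $y$. At most one line contributes to $n$. We write $h$ for the length of the slice at $\lambda$. The same description holds for a flag on $X'$, where a point $p_i\in C$ contributes $((M\cdot E_i)-\lambda)_+$.

\section{Reduction to one valuation}\label{reduction_section}

\subsection{Removing the fibers}

\begin{lemma}\label{trace_lem}
Let $M=-K+B+b'F$ with $b'\geq0$. Suppose that $\varphi$ is so large off one valuation $v$ that only $v$ matters in the definition of $G$. If the fiber $F_z$ contains the center of $v$, or is smooth and meets it, then
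\[
W_{[F_z]}(M,\varphi)\leq2(A(v)+v(B)+\varphi(v))-(2-\varepsilon_z^2/2)\,v(F_z).
\]
\end{lemma}

\begin{proof}
We may assume $\varphi(v)=0$. We use \eqref{trace_eq} and Lemma \ref{local_lem} (1). A smooth fiber gives $2(A(v)-v(F_z))$. For a singular fiber, write $\varepsilon=\varepsilon_z$, $e=v(E_z)$, $e'=v(E'_z)$ and $\delta=A(v)-e-e'$. The components have degrees $\varepsilon$ and $2-\varepsilon$, and the asserted bound is
\[
2\delta+e(2-\varepsilon)^2/2+e'\varepsilon^2/2.
\]
If the center contains the node, the two flags at the node give $(\delta+e')\varepsilon^2/2+(\delta+e)(2-\varepsilon)^2/2$, which suffices.

Otherwise the center is a point of a single component $C$, of degree $x$ say. This component contributes at most $\delta x^2/2$. For the other one, use its flag at the node. We have $\ord_C\Gamma\leq u$, hence $v(\Gamma)\leq v(C)u+\delta(x+u)$. Integrate over $0\leq u\leq2-x$. The total is $2\delta+v(C)(2-x)^2/2$.
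\end{proof}

\begin{proposition}\label{fiber_prop}
Let $\zeta=(L,\varphi)$. After adding a constant to $\varphi$, there are $v\in\Sigma$ and $\zeta^0=(-K+B,\varphi^0)$ with $\varphi^0\geq\varphi$ such that
\begin{equation}\label{dominant_eq}
g(v'):=A(v')+v'(B)+\varphi^0(v')\geq0\ \text{ for all }v'\in\Sigma,\qquad g(v)=0,
\end{equation}
and $Z_a(\zeta)\geq Z_a(\zeta^0)+D(v)$.
\end{proposition}

\begin{proof}
We may assume $b>0$. Put $g_0(v'):=A(v')+v'(B)+\varphi(v')$. Call $v'$ \emph{horizontal} if its center is not contained in a fiber. For each fiber containing the center of a member of $\Sigma$, consider the increasing concave piecewise linear function
\[
c_z(\theta):=\min\{g_0(v')+\theta v'(F_z)\mid v'\in\Sigma,\ v'(F_z)>0\}.
\]
Let $\vartheta_z$ be the least $\theta\geq0$ with $c_z(\theta)\geq0$. Add to $\varphi$ the least constant for which $\sum\vartheta_z\leq b$ and $g_0\geq0$ on all horizontal members of $\Sigma$.

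Divide the intervals $[0,\vartheta_z]$ into pieces on which $c_z$ is linear. The $j$-th piece has a length $\mu_j$, a fiber $F_{z_j}$, a valuation $v_j$ computing $c_{z_j}$, and a slope $N_j=v_j(F_{z_j})$. If $\sum\vartheta_z<b$, add one piece of the remaining length, with a general fiber, $N_j=0$, and a horizontal $v_j$ such that $g_0(v_j)=0$. Put
\[
\psi_j(v'):=\min\{v'(F_{z_j}),N_j\},\qquad\sF_j:=(F,-\psi_j),
\]
and $\psi:=\sum\mu_j\psi_j$, $\sF:=\sum\mu_j\sF_j$, $\zeta^0:=\zeta-\sF$.

Let $v'(F_z)>0$, and let $\theta\in[0,\vartheta_z]$ separate the slopes of $c_z$ which exceed $v'(F_z)$ from the others. Then
\[
g(v')=g_0(v')+\theta v'(F_z)+c_z(\vartheta_z)-c_z(\theta)\geq c_z(\vartheta_z)\geq0.
\]
Thus $g\geq0$, and the same formula shows $g(v_j)=0$ for all $j$. Since $\bK=(0,g)+[B]+\sF-\zeta$, homogeneity gives
\begin{equation}\label{euler_eq}
Z_a(\zeta)=(W_{(0,g)}+W_{[B]}+W_\sF-\alpha W)(\zeta),\quad Z_a(\zeta^0)=(W_{(0,g)}+W_{[B]}-\alpha W)(\zeta^0).
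\end{equation}

We use two effective divisors. First, $\sF_j$ is the class of $[F_{z_j}]$ plus an effective combination of components $\sX_{v'}$ with $v'(F_{z_j})>0$. Second, write $N_j=p/q$, and let $s$ and $t$ be coordinates on the base of $|F|$ and on $\pr^1$, with $F_{z_j}=\{s=0\}$. Then $q(\sF_j+(0,N_j))$ is the class of the strict transform of $\{s^q=ct^p\}$ for general $c\in\C$. So Lemma \ref{mono_lem} gives the following when we subtract $x\sF_j$.
\begin{itemize}
\item $W_{(0,g)}$ does not increase.
\item $W_{[E_i]}$, for $i\in I$, increases by at most $xN_j\varepsilon_i$ if $i=z_j$, and does not increase otherwise.
\item $W_{\sF_k}$ increases by at most $2x\min\{N_j,N_k\}$ if $z_k=z_j$, and does not increase otherwise.
\end{itemize}
For the last item, use the second divisor for the smaller slope.

Put $e(x):=W_\sF(\zeta-x\sF)$ and $Q:=\sum\mu_j\psi(v_j)\leq b\sum\mu_jN_j$. The last item gives $e(0)\geq e(x)-2xQ$. By Lemma \ref{mono_lem}, raising $\varphi$ off $v_j$ can only increase $W_{\sF_j}$. So Lemma \ref{trace_lem} gives
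\[
e(x)\leq-\sum\mu_jN_j(2-\varepsilon_{z_j}^2/2)-2(1-x)Q.
\]
As $W(\zeta)-W(\zeta^0)=\int_0^1e$ and $1\leq\alpha\leq2$, we obtain
\begin{align*}
Z_a(\zeta)-Z_a(\zeta^0)&\geq-\sum\mu_jN_j\varepsilon_{z_j}(1-\varepsilon_{z_j})-Q-(\alpha-1)\int_0^1e\\
&\geq\sum\mu_jN_j\left(2\alpha-2-\kappa_{z_j}\right)-(2-\alpha)Q\ \geq\ \sum\mu_jN_jD_{z_j}.
\end{align*}
Take for $v$ a valuation $v_j$ for which $N_jD_{z_j}$ is least.
\end{proof}

\subsection{Enlarging the exceptional curves}

For $\varepsilon_i\leq h\leq r_i$, put
\begin{equation}\label{ci_eq}
c_i(h):=\frac{\alpha(\gamma_i-\gamma(h))}{h(2-h)^2}.
\end{equation}
Then $c_i(\varepsilon_i)=(1-\varepsilon_i)/(2-\varepsilon_i)<1/2$ and $c_i(r_i)=0$. The function $c_i$ is decreasing, because $\gamma_i-\gamma(h)\leq1-h$ and $h^2(2-h)^2>(3h-2)(1-h)$.

\begin{proposition}\label{collar_prop}
If $\zeta^0$ and $v$ satisfy \eqref{dominant_eq}, then $Z_a(\zeta^0)\geq\alpha J(v)$.
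\end{proposition}

\begin{proof}
For $h_j\in[\varepsilon_j,r_j]$, evaluate everything at $\zeta':=\zeta^0-\sum(h_j-\varepsilon_j)[E_j]$. Put $T_j:=W_{[E_j]}$ and
\[
\Lambda:=W_{(0,g)}+\sum_j(2-h_j)c_j(h_j)T_j-\alpha W.
\]
At $h_j=\varepsilon_j$ we have $\Lambda=Z_a(\zeta^0)$ by \eqref{euler_eq}. At $h_j=r_j$ the class is $\tilde L$, and $\Lambda\geq-\alpha W\geq\alpha J(v)$; the last inequality follows by keeping only the condition imposed by $v$. So it suffices to find a path between these points along which $\Lambda$ does not increase.

Let one coordinate $h=h_i$ increase. Put $\rho:=2-h$, $T:=T_i$, $m:=T/(\rho h)$ and $Y:=W_{(0,g)}+\sum_{j\neq i}(1-h_j)T_j$. Then $dW=-T\,dh$ and
\[
W_{\bK+[E_i]}=Y-3W+\rho T.
\]
Take a flag on $E_i$. By \eqref{trace_eq}, the decrease of $W_{\bK+[E_i]}$ between two values of $h$ is the $\tau$-derivative of the integral of $G_\tau$ over the corresponding strip of $\Delta_\tau$. The slices of this strip are $\tau\leq u\leq h-\tau$. By Lemma \ref{logform_lem}, the derivative is at least $-\int(G|_{u=0}+G|_{u=h})\,dh$. By concavity, this is at least $-\int2(T/h)\,dh$. Thus $dW_{\bK+[E_i]}\leq2(T/h)\,dh$ as measures, which is equivalent to
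\[
\rho^2h\,dm\leq-dY.
\]
The $i$-th summand of $\Lambda$ is $\alpha(\gamma_i-\gamma(h))m$. Its differential is $c_i\rho^2h\,dm+\alpha\,dW$. Hence
\[
d\Lambda\leq(1-c_i)\,dW_{(0,g)}+\sum_{j\neq i}\big((2-h_j)c_j-(1-h_j)c_i\big)\,dT_j.
\]
By Lemma \ref{mono_lem}, $dW_{(0,g)}\leq0$ and $dT_j\leq0$. The coefficient of $dT_j$ is nonnegative if $h_j=\varepsilon_j$ or $c_i\leq2c_j$.

Now, for $k=1,2,\dots$, move the coordinates with $c_i>2^{-k-1}$, one at a time, until $c_i=2^{-k-1}$. Along this path $d\Lambda\leq0$, and the path converges to $(r_j)_j$.
\end{proof}

\section{Estimates by flags}\label{flag_section}

In this section we assume that $\beta_L(\ord_C)>0$ for every line $C$. Unless stated otherwise, $a=a_0$.

\subsection{Numerical lemmas}

\begin{lemma}\label{git_lem}
We have $\sum\gamma_i>3\gamma_1$ in type P, and $\sum\gamma_i>2\gamma_1$ in type Q.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{lower_eq}, $\sum_{i\geq2}\varepsilon_i$ is at most $2$ in type P and at most $1$ in type Q. Let $C$ be $E_1$ in type P, and the section of $|F|$ given by a ruling through $p_1$ in type Q. Compare the polygon of $L$ for a flag on $C$ with the toric polygon obtained by ignoring the $p_i$ with $i\geq2$. The slice at distance $x$ from the far edge is shorter by at least $\sum_{i\geq2}(\varepsilon_i-x)_+$. Comparing areas shows that equality holds. The same is true for $L+\tau K$. So each $p_i$ with $i\geq2$ contributes to \eqref{beta_eq} like a corner on the far edge. By Lemma \ref{toric_lem}, $(L^2)\beta_L(\ord_C)/\alpha$ equals $\sum\gamma_i-3\gamma_1$ in type P and $\sum\gamma_i-2\gamma_1$ in type Q. This is a contradiction.
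\end{proof}

For $0\leq x\leq1$, put $n_j(x):=(r_j-x)_+$. For a function $T$ on $[0,1]$, put
\[
\Phi(T):=\int_0^1T(4-2x-T)\,dx=\int_0^1T(2-2x)\,dx+\int_0^1T(2-T)\,dx.
\]
It is monotone on functions $T\leq2-x$. For $T=n_j$, both of the last integrals equal $\gamma_j$. If $0\leq T\leq2$, $T(1)=0$ and $|T'|\leq k$, then
\begin{equation}\label{slope_eq}
\int_0^1T(2-T)\,dx\geq\gamma(T(0))/k.
\end{equation}
Let $m$ run over at most three indices, let $0<r\leq1$, and let $T=\min\{\sum n_m,(r-x)_+\}$. Then
\begin{equation}\label{three_eq}
\int_0^1T(2-T)\,dx\geq\min\Big\{\frac12\sum\gamma_m,\ \frac{\gamma(r)}{3}\Big\}.
\end{equation}
Indeed, if $\sum r_m\leq r$, then $T=\sum n_m\leq1$ and $\int T\geq\sum\gamma_m/2$. Otherwise \eqref{slope_eq} applies.

\begin{definition}
Given a set of at most four of the points $p_l$, put $S:=\sum n_l$ and $S^*:=\min\{S,2-2x\}$. We call the set \emph{small} if $\Phi(S^*)\leq4/3$.
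\end{definition}

\begin{lemma}\label{small_lem}
For a small set, $\sum\gamma_l<25/24$, and the second largest $\varepsilon_l$ is less than $5/8$.
\end{lemma}

\begin{proof}
By monotonicity, it suffices to show that $\sum\gamma(r_l)=25/24$ implies $\Phi(S^*)>4/3$. We have $S(0)\geq25/16$. If $S(0)\leq2$, then $S^*=S$, and \eqref{slope_eq} gives $\Phi\geq25/24+\gamma(25/16)/4>4/3$.

Let $S(0)>2$. The tangent line to $\gamma$ at $1/2$ gives $r-2/9\leq4\gamma(r)/3$ on $[0,1]$. Hence $S-(2-2x)\leq5/18-2x$ for $x\leq2/9$, and $S\leq2-2x$ for $x\geq2/9$ by convexity. So $\int(S-S^*)(2-2x)\leq25/648<1/24$. Therefore $\Phi>1+\gamma(2)/4=4/3$.

Two points with the same $r$ give $\Phi=4r^2-2r^3$, which exceeds $4/3$ at $r=3/4$. So the second largest $\gamma_l$ is less than $27/64$. Now use \eqref{lower_eq}.
\end{proof}

Call a fiber $F_z$ \emph{bad} if $b>0$ and $D_z\leq0$. By \eqref{kappa_eq}, a bad fiber is singular.

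\begin{lemma}\label{bad_lem}
Let $F_z$ be bad, and let $l\in I$ have the largest $\varepsilon_l$. Put $t:=\gamma_l-\gamma_z$, $g:=\sum_{m\in I\setminus\{z,l\}}\gamma_m$ and $\eta:=-bD_z/\alpha$. Then
\[
g>t>0,\qquad\gamma_l>19/36,\qquad2\eta<\min\{3t/2,\ 1/12\}.
\]
In type P, moreover, $g>t+2(2/3-\gamma_l)$.
\end{lemma}

\begin{proof}
By Lemma \ref{git_lem}, each $\gamma_i$ with $i\in I$ is less than the sum of the others in $I$. Since $\alpha\gamma_i=2\kappa_i+a\varepsilon_i^3/3$, the ratio $\kappa_i/\gamma_i$ decreases with $\varepsilon_i$. So, if $\varepsilon_z$ were largest, \eqref{kappa_eq} would give $D_z>0$. Hence $t>0$. The bounds on $g$ follow from Lemma \ref{git_lem}.

As $|I|\geq3$, we have $0\leq-2D_z<\kappa_z-\kappa_l$. Thus $\varepsilon_l>1/a$ and $\kappa_z>\kappa_l\geq1-a/2$. Then \eqref{kappa_eq} gives $b(a-1)<\frac32(2-a)$. The inequalities
\[
\kappa_z-\kappa_l\leq(a-1)(\varepsilon_l-\varepsilon_z),\qquad\alpha t\geq(2-a)(\varepsilon_l-\varepsilon_z)
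\]
now give $2\eta<3t/2$. From $\kappa_z-\kappa_l\leq(a-1)^2/(2a)$ and $a\alpha=2+(2-a)(a-1)$, we get
\[
2\eta<\frac34\cdot\frac{(2-a)(a-1)}{a\alpha}\leq\frac1{12}.
\]
Finally, $\varepsilon_l>1/a$ gives $\gamma_l>(3a+1)/(3a^2\alpha)$. This exceeds $19/36$, because $19s^3-21s+10>0$ for $s=a-1\in[0,1]$.
\end{proof}

\subsection{Barycenters}

We use the polygon of $\tilde L$ for flags $(E_i,y)$ on $X$ and for flags $(C,y)$ on $X'$. Put $\lambda_*:=2-r_i$ in the first case and $\lambda_*:=1$ in the second. Set
\[
J_1:=\int_{\Delta(\tilde L)}(\lambda_*-\lambda),\qquad J_2:=\int_{\Delta(\tilde L)}(1-u).
\]
Note that $J_1=J(\ord_C)$, where $C$ is the curve of the flag. If the center of $v$ contains $y$, Lemma \ref{local_lem} gives
\begin{align}
J(v)&\geq v(C)J_1+(A(v)-v(C))J_2,\label{az1_eq}\\
J(v)&\geq\xi_1J_1+\xi_2(J_1+J_2)\quad\text{if $v$ is tangent to $C$}.\label{az2_eq}
\end{align}
Here $A$ and $v(C)$ are computed on the surface of the flag. On $X'$ we use $A_{X'}(v)=A(v)+\sum v(E_i)$.

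The \emph{cluster} of the line $L_{ij}$ in type P, or of $E_i$ in type Q, is the set of the remaining $7-d$ points.

\begin{proposition}\label{flag_prop}
There is $c>0$ such that $\alpha J(v)+D(v)\geq cA(v)$ for all $a$ close to $a_0$ and all valuations $v$, with the following possible exceptions.
\begin{itemize}
\item[(E1)] Type P: the center of $v$ is a point $E_i\cap L_{ij}$.
\item[(E2)] Type P: $v$ is a multiple of $\ord_{L_{ij}}$, or is tangent to $L_{ij}$ at a point outside $E_i\cup E_j$; moreover $\varepsilon_l<\min\{\varepsilon_i,\varepsilon_j\}$ for all other $l$.
\item[(E3)] Type Q: the center of $v$ lies in some $E_i$.
\end{itemize}
In each exception, the line $L_{ij}$ {\rm(}resp.\ $E_i${\rm)} has a small cluster, and if $b>0$ it lies in a fiber which is not bad. We call these lines \emph{critical}.
\end{proposition}

\begin{proof}
Only finitely many polygons occur below, and they vary continuously with $a$. So it suffices to prove strict inequalities at $a=a_0$. Away from the bad fibers, we need the coefficients in \eqref{az1_eq} or \eqref{az2_eq} to be positive. On a bad fiber we need an additional $\eta v(F_z)$. If the center of $v$ is a curve, we choose a general point $y$ on it.

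\emph{Step 1: type P, flags $(E_i,y)$.} Put $x:=3-r_i-\lambda$, so that $h=3-x-n-n'$. The line $L_{ij}$ contributes $n_j(x)$. A conic through $p_i$ and four points $p_l$ contributes $(\sum r_l-3-x)_+$, which is at most each of these $n_l$. We have
\begin{equation}\label{parabolic_eq}
J_1=\int(x-1)h,\qquad2J_2=J_1+\int(n'-n)h.
\end{equation}
The range $x\geq1$ contributes $4/3-\gamma_i$ to both. If $\sum_{j\neq i}r_j\leq3$, the bound $h\leq3-x-\sum_{j\neq i}n_j$ gives $J_1\geq\frac12\sum_{j\neq i}\gamma_j-\gamma_i$. Otherwise decrease the $r_j$ in this bound until their sum is $3$; then $\sum\gamma(r_j)\geq5\gamma(3/5)=36/25$ by convexity. Thus
\begin{equation}\label{J1P_eq}
J_1\geq\min\Big\{\frac12\Big(\sum_j\gamma_j-3\gamma_i\Big),\ \frac4{75}\Big\}>0.
\end{equation}
We have $n\leq n'$, and so $J_2>0$, unless $y\in L_{ij}$ and $r_j>r_l$ for all $l\neq i,j$.

Let $y=E_i\cap L_{ij}$ for any $j$, and let $S$ belong to the cluster of $L_{ij}$. For $x\leq1$, the integrand of $2J_2$ is
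\[
h(x-1+n'-n)=(1-n)^2-(2-x-n')^2,
\]
and $n'\geq S$. Where a conic contributes to $n$, we have $S\geq n+3-3x$, so the integrand is nonnegative. Elsewhere $n\leq n_j$. Hence the integrand is at least $-\big((2-x-S)_+^2-(1-n_j)^2\big)_+$. Integrating, and using $1-n_j\geq x$ for the second bound, we get
\begin{equation}\label{J2P_eq}
2J_2\geq\Phi(\min\{S,1-x+n_j\})-\gamma_i-\gamma_j,\qquad2J_2\geq\Phi(S^*)-4/3.
\end{equation}
So, if $J_2\leq0$, the cluster is small and contains no point with $r_l=1$. In particular $L_{ij}$ then lies in a fiber if $b>0$. This is (E1).

\emph{Step 2: type P, $y\notin\bigcup E_i$.} Let $C\subset\pr^2$ be a straight line to which $v$ is tangent at $y$. If the center of $v$ is a curve, take its tangent line. Then \eqref{az2_eq} still holds, with $\xi_2=0$ if the center is $C$, and with $\xi_1=0$ otherwise.

Write $h=H-R$, where $R:=\sum_{p_i\in C}(r_i-\lambda)_+\leq2$. The function $H$ is concave and equals $3-\lambda$ near $0$. Since $n\leq3-\lambda-H$,
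\[
2(J_1+J_2)\geq\int(H-R)(H+R-2)=\int H(H-2)+\int R(2-R).
\]
The length of $\{H>s\}$ is concave in $s\in[0,3]$, so $\int H^2\geq2\int H$, with equality only if $H=3-\lambda$ on $[0,3]$. As $(\tilde L^2)<9$, we get $J_1+J_2>0$.

If $C$ contains no $p_i$, then $h/(3-\lambda)$ is nonincreasing and nonconstant on $[0,3]$, so $J_1>0$. If $p_i\in C$, then \eqref{az1_eq} shows that $J(\ord_C)$ is at least the number $J_2$ of the flag $(E_i,E_i\cap C)$. By Step 1, $J(\ord_C)\leq0$ can occur only in case (E2).

\emph{Step 3: type P, a bad fiber $F_z=E_z+L_{1z}$.} We use the notation of Lemma \ref{bad_lem}. By \eqref{J1P_eq}, $J(\ord_{E_z})>\eta$. We claim that $J_2>\eta$ for the flags on $E_1$ and $E_z$ at their points on $L_{1z}$.

Put $r:=1-r_l+r_z$, and let $T$ be as in \eqref{three_eq} with $m\in I\setminus\{z,l\}$. The argument of $\Phi$ in the first bound of \eqref{J2P_eq} is at least $n_l+T$. Since $x+n_l\leq1$, we have $\Phi(n_l+T)\geq2\gamma_l+\int T(2-T)$. Hence
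\[
2J_2\geq t-(2/3-\gamma_l)+\min\{g/2,\ \gamma(r)/3\}.
\]
By convexity and $\gamma_l>1/2$, we have $r_l-r_z\leq2t$, so $\gamma(r)\geq2/3-2t$. Thus $2J_2>\min\{3t/2,\gamma_l-4/9\}>2\eta$, as claimed.

In particular $J(\ord_{L_{1z}})>\eta$, and $L_{1z}$ is not critical. At any other point of $E_z$ we have $J_2>0$, because $r_1=1$. At any other point of $L_{1z}$, use the flag on $L_{1z}$. Here $n\leq(\lambda-1)_+$ and $h\leq2-(r_z-\lambda)_+-(\lambda-1)_+-n$, so $2J_2=\int(2-h-2n)h>0$. This treats all of $F_z$.

\emph{Step 4: type Q, flags on rulings.} Let $C$ be a ruling through $p_i$, and put $x:=2-\lambda$. The opposite ruling through $p_j$ contributes $n_j(x)$. Any further line through $p_j$ contributes at most $n_j$. Arguing as for \eqref{J1P_eq}, with $4\gamma(1/2)=5/6$, we get
\begin{equation}\label{J1Q_eq}
J_1\geq\min\Big\{\frac12\Big(\sum_j\gamma_j-2\gamma_i\Big),\ \frac1{12}\Big\}>0.
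\end{equation}
Let $y\neq p_i$. Then $2J_2=\gamma_i+\int_{x\leq1}(n'-n)(2-n-n')$. We have $n\leq n'$, so that $2J_2\geq\gamma_i$, unless the opposite ruling through $y$ contains a point $p_j$ with $r_j>r_m$ for all $m\neq i,j$. In that case $n=n_j$, and the integrand is at least $T(2-T)-n_j(2-n_j)$, where $T=\min\{\sum_{m\neq i,j}n_m,n_j\}$. So, whenever the opposite ruling contains a point $p_j$,
\begin{equation}\label{J2Q_eq}
2J_2\geq\gamma_i-\gamma_j+\min\Big\{\frac12\sum_{m\neq i,j}\gamma_m,\ \frac{\gamma_j}3\Big\}.
\end{equation}

Let $y=p_i$. The polygon is $[0,2]^2$ minus a corner of size $r_i$ at the origin and a region along the top edge. This region has a height $T(x)\in[S^*,2]$, where $S$ belongs to the cluster of $E_i$. As $\Phi(T)\geq\Phi(S^*)$, \eqref{az2_eq} gives
\begin{equation}\label{JE_eq}
J(\ord_{E_i})\geq J_1+J_2\geq\Phi(S^*)/2-\gamma_i.
\end{equation}

\emph{Step 5: type Q, away from bad fibers.} For a flag $(E_i,y)$, the two rulings through $p_i$ both contribute $(\lambda-\lambda_*)_+$, and no line contributes more. So $n\leq n'$, and $2J_2\geq J_1$ as in \eqref{parabolic_eq}. If $J_1\leq0$, the cluster is small by \eqref{JE_eq}. This is (E3).

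Let $y\notin\bigcup E_i$. If a ruling through $y$ contains some $p_i$, choose it with $r_i$ largest, and apply \eqref{J1Q_eq} and \eqref{J2Q_eq}. Otherwise choose a ruling $C$ through $y$ such that no line $\Gamma\ni y$ has $(C\cdot\Gamma)=2$. This is possible because the $(1,2)$- and $(2,1)$-curves are disjoint on $X$. Then $h=2-n-n'$ is nonincreasing and nonconstant on $[0,2]$, so $J_1>0$. A line through $y$ passes through at least three of the points, so $n'\geq3n$. Thus $2J_2=\int(n'-n)h>0$.

\emph{Step 6: type Q, a bad fiber $F_z$.} Let $C\subset X'$ be its image. By \eqref{J1Q_eq}, $J(\ord_C)>\eta$. For the flag $(C,p_z)$, \eqref{JE_eq} gives $J(\ord_{E_z})\geq J_1+J_2\geq t>\eta$. So $E_z$ is not critical. The node of $F_z$ is treated by \eqref{az2_eq} for this flag, and the other points of $E_z$ by Step 5.

At a point $y\neq p_z$ of $C$, the flag $(C,y)$ has $J_2>0$, unless $y$ lies on the opposite ruling through $p_l$. At that point use the flag on the opposite ruling. By \eqref{J2Q_eq}, $2J_2\geq\min\{3t/2,\gamma_l/3\}>2\eta$.
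\end{proof}

\section{Critical lines}\label{critical_section}

Fix a critical line. The index $l$ now runs over its cluster, and $a$ is so close to $a_0$ that
\begin{equation}\label{cluster_eq}
\sum\gamma_l\leq25/24.
\end{equation}
By \eqref{lower_eq}, $\sum\varepsilon_l<2$.

\subsection{The polygon of a critical line}\label{chart_section}

In type P, choose affine coordinates $z_1,z_2$ centered at $p_i$, with $L_{ij}=\{z_2=0\}$ and $p_j$ at infinity. In type Q, let $z_1,z_2$ be coordinates on the two factors, centered at $p_i$. Let $w$ be a monomial valuation with weights $(p,q)$, where $0\leq p<q$ in type P and $0<p\leq q$ in type Q. Then $w\in\sV(X)$. We call $w$ a \emph{critical valuation}.

Let $\nu=(x,y)$ be the exponent of the monomial $z_1^xz_2^y$ of least $w$-weight, ties being broken by the largest $x$. The cluster lies in the affine plane with coordinates
\[
(U,V)=(z_1/z_2,1/z_2)\ \text{ in type P},\qquad(U,V)=(1/z_1,1/z_2)\ \text{ in type Q}.
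\]
There $\nu$ selects the leading monomial $U^sV^t$ for a monomial order. For the class $-K+B$, we have $(s,t)=(x,3-x-y)$ in type P and $(s,t)=(2-x,2-y)$ in type Q. The point $o$ is $(1,1)$ in both systems.

Let $N(\varepsilon)\subset\R_{\geq0}^2$ be the limit Newton region of the initial ideals of $\bigcap_l\mathfrak m_{p_l}^{k\varepsilon_l}$. Its complement $R$ has area $e^2/2$, where $e^2:=\sum\varepsilon_l^2$ (see \cite{KK}). Products of linear forms show that $R\subset\{s+t\leq\sum\varepsilon_l\}$. Also $s+t\geq\max\varepsilon_l$ on $N(\varepsilon)$.

Ignoring the cluster gives a toric polygon, and $\Delta:=\Delta(-K+B)$ is contained in this polygon minus $R$. The areas agree, so the two are equal. Likewise $\Delta_\tau$ is the corresponding toric polygon intersected with $N_\tau:=N(\varepsilon-\tau)+\tau o$. The polygons for $L$ arise from these by moving the fiber edges outwards by $b$. By \eqref{beta_eq} and Lemma \ref{toric_lem} (2), the functional $\Fut$ of $\Delta$ satisfies
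\begin{equation}\label{sharp_eq}
\Fut(\ell_w)+D(w)=\frac{(L^2)}2\beta_L(w)+O(a-a_0)A(w),
\end{equation}
uniformly in $w$.

For $m\in[0,1]$, put $\varrho_\varepsilon(m):=\min_{N(\varepsilon)}(ms+(1-m)t)$. The edge with normal $(m,1-m)$ moves inwards with average speed $\psi_\tau(m):=1-(\varrho_\varepsilon-\varrho_{\varepsilon-\tau})(m)/\tau$.

\begin{lemma}\label{speed_lem}
We have $\psi_\tau\geq0$. For $0\leq m_1<m<m_2\leq1$,
\[
\frac{\psi_\tau(m_1)}{m-m_1}+\frac{\psi_\tau(m_2)}{m_2-m}\geq2.
\]
\end{lemma}

\begin{proof}
The area of $R$ is $\frac12\int(\varrho_\varepsilon')^2$. Since $N(\varepsilon)+N(\varepsilon')\subset N(\varepsilon+\varepsilon')$, we get $\int\varrho'_\varepsilon\varrho'_{\varepsilon'}\geq\sum\varepsilon_l\varepsilon'_l$. Hence $\int(\varrho'_\varepsilon-\varrho'_{\varepsilon'})^2\leq\sum(\varepsilon_l-\varepsilon'_l)^2$. The cluster has at most four points, so $\int(\psi_\tau')^2\leq4$. Also $\psi_\tau(0)=\psi_\tau(1)=1$.

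Integrate $2\psi'_\tau\chi\leq(\psi'_\tau)^2+\chi^2$, where $\chi$ takes the values $-2,k,2$ on the three intervals cut out by $m_1$ and $m_2$. This gives
\[
(2+k)\psi_\tau(m_1)+(2-k)\psi_\tau(m_2)\geq(m_2-m_1)(4-k^2)/2.
\]
For the first assertion, take $m_1=m_2$. For the second, take $2+k=4(m_2-m)/(m_2-m_1)$.
\end{proof}

Thus $(1-\tau)\Delta+\tau o\subset\Delta_\tau\subset\Delta$. Let $\sigma$ be a weak limit, as $\tau\to0$, of $\tau^{-1}$ times the area measure on $\Delta\setminus\Delta_\tau$. Let $\sigma+\omega$ be the same limit with $(1-\tau)\Delta+\tau o$ in place of $\Delta_\tau$. Then $\sigma$ and $\omega$ are nonnegative measures on $\partial\Delta$. On the toric edges, $\sigma$ is the lattice length. There $\omega=(1-\varepsilon_i)\sigma$ on the edge of $E_i$, and $\omega=0$ on the others. The rest of $\partial\Delta$ is the arc bounding $R$. Comparing areas shows that $\omega$ has mass $\alpha\theta$ on this arc, where $\theta:=\sum\theta_l$.

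For a convex function $f$, put $f^\flat(P):=\langle P-o,\nabla f(P)\rangle-f(P)$. On any sector of $\Delta$ with apex $o$, the divergence theorem gives
\begin{equation}\label{div_eq}
\int f\,d(\sigma+\omega)=\int(3f+f^\flat).
\end{equation}

\subsection{An inequality for convex functions}

Put $\Omega:=\Delta\cap\{s+t\leq2\}$. The point $o$ is the midpoint of the side $s+t=2$. In this subsection $\sigma$ and $\omega$ are restricted to $\Omega$.

Let $\mu$ be the sum of the area measure on $R$ and $\omega/\alpha$. For each $l$ we have
\[
\theta_l+\frac{\varepsilon_l^2}4\leq\frac6{11}\gamma_l,\qquad\theta_l+\frac{\varepsilon_l^2}2\leq\frac34\gamma_l,\qquad\varepsilon_l+a\theta_l\leq\frac74\gamma_l.
\]
By \eqref{gamma_eq}, these follow from $16\varepsilon^2-15\varepsilon+4\geq0$, from $\varepsilon\leq1$, and from $7a\varepsilon^2-9a\varepsilon+6\geq0$, respectively. So \eqref{cluster_eq} gives
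\begin{equation}\label{numbers_eq}
\theta+\frac{e^2}4\leq\frac{25}{44},\quad\int d\mu\leq\frac{25}{32},\quad\sum\varepsilon_l+a\theta<2,\quad\int(2-s-t)\,d\mu\leq\frac{25}{24}.
\end{equation}
For the last bound, use $s+t\geq\varepsilon_l$ on the arc, and $\int_R(2-s-t)\leq\gamma(e)\leq\sum\gamma(\varepsilon_l)$.

\begin{proposition}\label{convex_prop}
Every continuous convex function $f\geq0$ on $\Omega$ satisfies
\[
\int_\Omega\big((f^\flat)_++\alpha f\big)\geq\int_\Omega f\,d\omega.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to one crease.} Replace $f$ by its largest convex minorant which vanishes at $o$. On each ray from $o$, this replaces $f$ by a linear function on the initial segment where $f^\flat<0$. So $f^\flat$ becomes $(f^\flat)_+$, and the values on the arc do not change. By \eqref{div_eq}, it remains to show
\[
\mathcal U(f):=\int f\,d\sigma-a\int_\Omega f\geq0\qquad\text{when }f\geq0=f(o).
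\]
Take a fine finite subset of $\partial\Omega$ containing $o$ and the vertices, and pass to the convex envelope of the values of $f$ on it. This increases $f$, and it changes the boundary values arbitrarily little. The new function is linear on the cells of a subdivision by chords. Its tangent cone at $o$ is a nonnegative convex piecewise linear function on a half plane. Hence this cone is a sum of functions $\ell_+$ with $\ell$ affine and $\ell(o)=0$. Each chord missing $o$ adds a function $\ell_+$ with $\ell(o)<0$.

So let $f=\ell_+$, with $\eta:=-\ell(o)\geq0$. Let $c$ be the maximum of $f$ on the arc, let $\mathcal A$ be the area of $\{f>0\}$, and put $\mathcal I:=\int_\Omega f$. By \eqref{div_eq},
\begin{equation}\label{U_eq}
\mathcal U(f)=\eta\mathcal A+\alpha\mathcal I-\int f\,d\omega,\qquad3\,\mathcal U(f)=\alpha\int f\,d\sigma+a\eta\mathcal A-a\int f\,d\omega.
\end{equation}
Here $\int f\,d\omega\leq c\alpha\theta$. We may assume $c>0$.

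\emph{Step 2: $\ell\leq0$ on the side $s+t=2$.} After scaling, $\ell=\rho-ms-(1-m)t$, with $0<m<1$ and $\rho=1-\eta$. Each level segment of $f$ ends on two edges whose normals satisfy $m_1<m<m_2$. On the edge $m_k$, the density of $\sigma$ with respect to $|ds|+|dt|$ is at least the limit of $\psi_\tau(m_k)$, and $\ell$ varies at the rate $|m-m_k|$. By Lemma \ref{speed_lem}, $\ell_*\sigma$ has density at least $2$ on $(0,c)$. Hence $\int f\,d\sigma\geq c^2$.

Suppose $\mathcal U(f)<0$. Then $\mathcal I>c^2/a$, so $\mathcal I/c\geq\sqrt{\mathcal I/2}$. The level segments become longer as $\ell$ decreases, so $\mathcal A\geq2\mathcal I/c>2c/a$. As $a\alpha\leq9/4$, \eqref{U_eq} gives
\begin{equation}\label{cap_eq}
\frac{\mathcal U(f)}{\alpha c}\geq\frac89\eta+\sqrt{\mathcal I/2}-\theta.
\end{equation}
For $k\leq\rho$, the area of $\Omega\cap\{ms+(1-m)t\leq k\}$ is at least $2k^2-e^2/2$. Integrating in $k$ gives the first inequality in
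\[
\sqrt{\mathcal I/2}\geq\Big(\rho-\frac e2\Big)\sqrt{\frac{\rho+e}3}\geq\frac1{\sqrt3}-\frac{\sqrt3}2\eta-\frac{\sqrt3}8e^2.
\]
With $z=\sqrt{\rho+e}$, the second reads $(z-1)^2(2z+1)-3e(z-1)+3e^2/4\geq0$. This is clear for $z\leq1$, and for $z\geq1$ the left side is at least $3(z-1-e/2)^2$. By \eqref{numbers_eq}, the right side of \eqref{cap_eq} is therefore at least $1/\sqrt3-25/44>0$. This is a contradiction.

\emph{Step 3: the remaining case.} By symmetry, assume $\ell(2,0)>0$. The line $\ell=0$ meets the side $s+t=2$ between $(2,0)$ and $o$, and it meets the rest of $\partial\Omega$ at a point $P$. Write $\ell=\ell_1+\ell_2$, where $\ell_1$ vanishes at $P$ and $(2,0)$, and $\ell_2$ vanishes at $P$ and $o$. Then $\ell_+\leq(\ell_1)_++(\ell_2)_+$, with equality on the support of $\sigma$. Step 2 applies to $\ell_1$. So we may assume $\eta=0$.

If $\ell(0,0)\leq\ell(2,0)$, then $f\geq c$ on the segment $[\sum\varepsilon_l,2]\times\{0\}$. By \eqref{U_eq} and \eqref{numbers_eq},
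\[
3\,\mathcal U(f)\geq\alpha c\Big(2-\sum\varepsilon_l-a\theta\Big)>0.
\]
Otherwise, after scaling, $\ell=(1-k)(2-s-t)+k(1-t)$ with $0<k<1$. The integral of $\ell_+$ over the triangle $\Omega\cup R$ is $4/3-2k/3+k^2/6$, and $\ell_+\leq(1-k)(2-s-t)+k$ there. Hence
\[
\frac{\mathcal U(f)}\alpha=\int_{\Omega\cup R}\ell_+-\int\ell_+\,d\mu\geq\frac7{24}-\frac{13}{32}k+\frac{k^2}6>0.\qedhere
\]
\end{proof}

\subsection{The estimate along a critical line}

Each toric edge $E_i$ of $\Delta$ cuts a corner at size $\varepsilon_i$. Consider the trapezoid between the cuts of sizes $\varepsilon_i$ and $r_i$. These trapezoids and $\Omega$ have disjoint interiors. Let $\Pi$ be the rest of $\Delta$.

\begin{lemma}\label{polygon_lem}
Let $\zeta^0$ satisfy \eqref{dominant_eq}, and let $G$ be its concave transform. Let $\ell$ be affine with $\ell(o)=0$, and suppose that $f:=\ell-G\geq0$ on $\Omega$. Then
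\[
Z_a(\zeta^0)\geq\Fut(\ell)+\int_\Pi\big((f^\flat)_++\alpha f\big).
\]
\end{lemma}

\begin{proof}
Since $\zeta^0+\tau\bK=(1-\tau)\zeta^0+\tau[B]+\tau(0,g)$, we have $G_\tau((1-\tau)P+\tau o)\geq(1-\tau)G(P)$. Together with Lemma \ref{logform_lem}, this gives $\liminf(G_\tau-G)/\tau\geq(-f^\flat)_+$ almost everywhere. By Fatou's lemma, $W_\bK(\zeta^0)\geq\int_\Delta(-f^\flat)_+-\int G\,d\sigma$. By \eqref{div_eq},
\[
Z_a(\zeta^0)\geq\Fut(\ell)+\int_\Delta\big((f^\flat)_++\alpha f\big)-\int f\,d\omega.
\]
The contribution of $\Omega$ is nonnegative by Proposition \ref{convex_prop}.

In the trapezoid of $E_i$, write the mean of $f$ on the cut of size $h$ as $(2-h)m(h)$. The integral of $f^\flat$ over this cut is $-h(2-h)^2m'(h)$, plus the two end values of $f$, minus twice the mean. By convexity it is at least $-h(2-h)^2m'(h)$. Multiply by the function $c_i(h)\in[0,1]$ of \eqref{ci_eq}, and integrate by parts. Over the trapezoid we obtain
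\[
\int(f^\flat)_+\geq-\alpha\int_{\varepsilon_i}^{r_i}(\gamma_i-\gamma(h))m'(h)\,dh=\int f\,d\omega-\alpha\int f.
\]
So its contribution is nonnegative as well.
\end{proof}

\begin{proposition}\label{critical_prop}
Assume that $\beta_L/A$ has a positive lower bound on the lines and on the critical valuations. Then there is $c>0$ with the following property. If $a$ is close to $a_0$, if $\zeta^0$ and $v$ satisfy \eqref{dominant_eq}, and if $v$ is one of the exceptions {\rm(E1)--(E3)}, then $Z_a(\zeta^0)+D(v)\geq cA(v)$.
\end{proposition}

\begin{proof}
By \eqref{sharp_eq}, $\Fut(\ell_w)+D(w)\geq c'A(w)$ for all critical $w$, with $c'>0$ fixed. By \eqref{dominant_eq}, $G$ is at most the concave transform of $\Gamma\mapsto v(\pi_*\Gamma)-A_{X'}(v)$.

In (E1) and (E3), the center of $v$ on $X'$ is $p_i$. We take $w$ and $\delta$ from Lemma \ref{local_lem} (2), exchanging $z_1$ and $z_2$ in type Q if necessary. Then $w$ is critical, $D(v)=D(w)$ and $A(v)=A(w)+\delta$.

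\emph{Case 1: {\rm(E1)}, or {\rm(E3)} with $p<q$.} The Newton segment has lattice length at most $x/2$. So $\ell=\ell_w$ gives $f\geq\delta(1-x/2)$, which is nonnegative on $\Omega$. The mean of $x$ over $\Pi$ is less than $2$. In type Q this is clear, and in type P the slice of $\Pi$ at height $y$ has midpoint $x\leq2-y$. Now apply Lemma \ref{polygon_lem}.

\emph{Case 2: {\rm(E3)} with $p=q$.} The length is at most $\min\{x,2-y\}$. So $\ell=\ell_w+\delta(1-y)$ gives $f\geq\delta(2-x-y)_+$, and $\int_\Pi f\geq\delta(4/3-\gamma_i)$. By \eqref{div_eq} and \eqref{numbers_eq},
\[
\Fut(1-y)=\frac{\alpha\gamma_i}2+\alpha\int(1-y)\,d\mu\geq\alpha\Big(\frac{\gamma_i}2-\frac{25}{32}\Big).
\]
Hence $Z_a(\zeta^0)\geq\Fut(\ell_w)+7\delta/32$.

\emph{Case 3: {\rm(E2)}.} Put $C:=L_{ij}$ and $w:=\ord_C$, so that $\ell_w=y-1$. Label the points so that $\varepsilon_i\leq\varepsilon_j$. Let $\varepsilon'\geq\varepsilon''$ be the two largest weights of the cluster, and put $k:=\varepsilon'+\varepsilon''$. We first claim that
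\begin{equation}\label{asym_eq}
\Fut(s-t)\geq-k^2/4.
\end{equation}
By \S\ref{polygon_section}, the mean of $s-t$ on the slice of $\Delta_\tau$ at height $y$ is
\[
(\varepsilon_i-y)_+-(\varepsilon_j-y)_++n(y),\qquad n(y):=\sum_{l<l'}(\varepsilon_l+\varepsilon_{l'}-3+y)_+.
\]
The first two terms contribute $3\alpha(\gamma_j-\gamma_i)/2\geq0$ by Lemma \ref{toric_lem}. Let $3-k_0$ be the largest value of $y$ on $\Delta$, and put $n_0:=n(3-k_0)$. The top slice has length $k_0-n_0$. In $\Delta_\tau$ the slices are shorter by $2\tau$. The top moves by at most $\tau$, because differentiating a polynomial lowers its degree by at least one and its multiplicities by at most one. Since $n$ is convex and vanishes for $y\leq3-k$,
\[
\Fut(n)\geq-n_0(k-k_0)-n_0(k_0-n_0)\geq-k^2/4.
\]
This proves \eqref{asym_eq}.

For the flag on $C$ at the center of $v$, we have $\lambda=y$ and $u\leq x-(\varepsilon_i-y)_+$. Apply Lemma \ref{local_lem} (1) if $\Fut(\ell_w)\leq0$, and (3) otherwise. We obtain
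\[
G\leq\xi'\ell_w+\xi\big(\ell'-(\varepsilon_i-y)_+\big),\qquad\xi\geq0,\quad0\leq\xi'\leq v(C),\quad\xi'+2\xi\geq A(v),
\]
where $\ell'=x-1$ in the first case and $\ell'=x+y-2$ in the second. (If $v$ is a multiple of $w$, take $\xi=0$.) Thus $2\ell'=s-t\mp\ell_w$, and in both cases $\Fut(\ell')\geq-k^2/8$.

Take $\ell=\xi'\ell_w+\xi\ell'$. Then $f\geq0$, and $f\geq\xi\varepsilon_i$ on $\{y=0\}$. The region $\Pi$ contains the triangle with apex $o$ over a segment of $\{y=0\}$ of length $3-r_i-r_j\geq1$. On it, $(f^\flat)_++\alpha f\geq(f^\flat+3f)/3$. By \eqref{div_eq} and Lemma \ref{polygon_lem}, and since $D(v)\geq\xi'D(w)$,
\[
Z_a(\zeta^0)+D(v)\geq c'\xi'+\xi\Big(\frac{\varepsilon_i}3-\frac{k^2}8\Big).
\]
By Lemma \ref{small_lem}, $k^2\leq\varepsilon'(1+\varepsilon'')^2<\frac{169}{64}\varepsilon_i<\frac83\varepsilon_i$. So the last coefficient is positive.
\end{proof}

\section{Proofs of the main theorems}\label{proof_section}

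\begin{thm}\label{sufficient_thm}
If $\beta_L/A$ has a positive lower bound on the lines and on the critical valuations, then $(X,L)$ is uniformly K-stable.
\end{thm}

\begin{proof}
Let $\zeta=(L,\varphi)$ be a test configuration. Normalize $\varphi$ and choose $v$ as in Proposition \ref{fiber_prop}. By Propositions \ref{collar_prop}, \ref{flag_prop} and \ref{critical_prop}, we have $Z_a(\zeta)\geq cA(v)$. Here $c>0$ is independent of $\zeta$ and of $a$ close to $a_0$.

We have $\varphi(v)\leq0$, and the $\alpha$-invariant of $L$ is positive. So $\max G$ is at most a fixed multiple of $A(v)$. By \eqref{DF_eq}, there is a constant $C$ depending only on $(X,L)$ such that
\[
\frac{(L^2)}2J^{\NA}\leq CA(v)-W(\zeta).
\]
If $a_0<2$, fix $a>a_0$ close to $a_0$ with $C(a-a_0)\leq c$. Then $Z_{a_0}(\zeta)\geq cA(v)-(a-a_0)W(\zeta)$, so $\DF\geq(a-a_0)J^{\NA}$. If $a_0=2$, then $L=-K$, and \eqref{euler_eq} also gives $Z_{a_0}(\zeta)\geq-W(\zeta)$. Hence $(1+C/c)\DF\geq J^{\NA}$.
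\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Theorem \ref{ytd_thm} gives (1)$\Leftrightarrow$(2)$\Rightarrow$(3). Every $v\in\sV(X)$ satisfies $v\geq\frac12A(v)\ord_C$ for some line $C$, so (3) implies (4). Theorem \ref{sufficient_thm} gives (4)$\Rightarrow$(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite_thm}]
The conditions are necessary by Theorem \ref{mainthm}. For the converse, parametrize the critical valuations of \S\ref{chart_section} by $\chi:=w(V)/w(U)\in[1,\infty)$. The values $\chi=1$ and $\chi=\infty$ correspond to two lines, and $\chi=2$ to the blowup of their intersection point. Suppose that $N(\varepsilon)$ is independent of $\chi$ on an open interval, for all $\varepsilon$. Then $S_M(w)$ is linear in $w$ on the corresponding closed cone for all $M$ near $L$, and so is $\beta_L(w)$. By Theorem \ref{sufficient_thm}, it suffices to prove this independence on $(1,\infty)$ if $d=5$, and on $(1,2)$ and $(2,\infty)$ if $d=4$.

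The points of the cluster have distinct coordinates $U$. If $d=5$, or if $\chi>2$, they lie on a graph $V=P(U)$ with leading monomial $V$. So $N(\varepsilon)\supset\{s\geq\sum(\varepsilon_l-t)_+\}$, and comparing areas gives equality.

Let $d=4$ and $1<\chi<2$. The lines joining the three points have leading monomial $V$, and the parabola $V=P(U)$ through them has leading monomial $U^2$. Consider an effective class of degree $k$ with multiplicities $\varepsilon_l$. Products of the joining lines give $(0,k)\in N(\varepsilon)$. The fixed part has degree $n=\sum_{l<l'}(\varepsilon_l+\varepsilon_{l'}-k)_+$. The nef part is a combination of the parabola and of lines on which $U$ is constant. Thus $(k-n,n)\in N(\varepsilon)$. The segments between these points fill $N(\varepsilon)$, again by comparing areas.
\end{proof}

\begin{remark}\label{quintic_rmk}
Let $d=5$, let $C$ be a line, and let $C_1,C_2,C_3$ be the lines meeting it. Put
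\[
h(\lambda):=(L\cdot C)+\lambda-\sum_{j=1}^3(\lambda-(L\cdot C_j))_+,
\]
and let $T$ be the least positive number with $\int_0^Th=(L^2)/2$. By \S\ref{polygon_section} and \eqref{beta_eq}, the condition $\beta_L(\ord_C)>0$ reads
\[
\big(2T+h(0)+h(T)\big)\int_0^T\lambda h(\lambda)\,d\lambda>\big(T^2+Th(T)\big)\int_0^Th(\lambda)\,d\lambda.
\]
\end{remark}

\begin{example}\label{quartic_ex}
Let $d=4$. Take $L$ of type P with $b=0$ and
\[
\varepsilon_1=3\varepsilon+\tfrac{51}{10}\varepsilon^2,\qquad\varepsilon_2=3\varepsilon+\tfrac{22}5\varepsilon^2,\qquad\varepsilon_3=\varepsilon_4=\varepsilon_5=\varepsilon,
\]
where $\varepsilon>0$ is small. For the line $L_{12}$, the region $R$ is a triangle. Its legs are $(2\varepsilon,3\varepsilon/2)$ for $1<\chi<2$, and $(3\varepsilon,\varepsilon)$ for $\chi>2$. Using \eqref{beta_eq}, we find that $\frac12(L^2)\beta_L$ takes the values
\[
\tfrac15\varepsilon^2,\qquad\tfrac{23}{10}\varepsilon^2,\qquad\tfrac14\varepsilon^2,\qquad-\tfrac3{10}\varepsilon^2,
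\]
up to $O(\varepsilon^3)$, on $E_1$, $E_2$, $L_{12}$ and the blowup of $E_1\cap L_{12}$, respectively. On every other line it is positive and at least of order $\varepsilon$. Thus all $16$ lines have $\beta_L>0$, but $L$ contains no cscK metric.
\end{example}

\end{document}
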